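\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\textbf{Morita equivalences of Kauffman bracket skein algebras and the detection of fibers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\K$ be a field of characteristic zero with a transcendental element $q^{\frac12}$. For a closed surface of genus at least $3$, we classify the invertible bimodules over its Kauffman bracket skein algebra over $\K$: each comes from a unique mapping class and sign change. We also show that an irreducible atoroidal cobordism between closed surfaces of genus at least $2$ is a product if and only if its skein module is an invertible bimodule. Thus generic skein modules detect the fibers of closed hyperbolic $3$-manifolds.
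\end{abstract}

\section{Introduction}

Fix a commutative ring $R$ and a unit $q^{\frac12}\in R$. The \emph{Kauffman bracket skein module} $\cS(M;R)$ of an oriented $3$-manifold $M$ is spanned by the isotopy classes of framed links in $M$, including the empty link $\emptyset$, subject to
$$L_\times=q^{\frac12}L_0+q^{-\frac12}L_\infty,\qquad L\sqcup\bigcirc=-(q+q^{-1})L.$$
For an oriented surface $\Sigma$, stacking turns $\cS(\Sigma\times[0,1];R)$ into the \emph{skein algebra} $\cS(\Sigma;R)$. A cobordism between two surfaces gives a bimodule over their skein algebras.

The multi-curves of $\Sigma$ form a basis of $\cS(\Sigma;R)$ \cite{SW07}. For $R=\C$ and $q^{\frac12}=-1$ one recovers the coordinate ring of the ${\rm SL}(2,\C)$-character variety \cite{Bu97,PS00,PS19}.

Problem 1.92 (J) of \cite{Ki97} asks for the structure of these algebras. Finite generation is due to Bullock \cite{Bu99}. Presentations were found by Bullock and Przytycki \cite{BP00} for small surfaces and by Chen \cite{Ch24} for all planar surfaces; the preprint \cite{Pres} treats general surfaces. A presentation does not tell us how much topology the algebra and its modules remember. Since $3$-manifolds enter as modules and bimodules, two questions are basic. Which bimodules are invertible? Which cobordisms give invertible bimodules? On the classical side, March\'e and Simon \cite{MS21} determined the automorphisms of the character variety of a closed surface. We know of no earlier work on either question for the generic skein algebra.

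In this paper we prove the following, over any field $\K$ of characteristic zero in which $q^{\frac12}$ is transcendental over $\Q$, for instance $\K=\Q(q^{\frac12})$.
\begin{itemize}
\item If $\Sigma$ is closed of genus at least $3$, then the group of invertible $\cS(\Sigma;\K)$-bimodules is $H^1(\Sigma;\Z/2)\rtimes{\rm Mod}(\Sigma)$ (Theorem \ref{thm:main}). So the mapping class group can be read off from the category of modules alone.
\item An irreducible atoroidal cobordism between closed surfaces of genus at least $2$ has an invertible skein bimodule only if it is a product (Theorem \ref{thm:product}). Hence a non-separating surface of genus at least $2$ in a closed hyperbolic $3$-manifold is a fiber exactly when the skein bimodule of its complement is invertible (Corollary \ref{cor:fiber}).
\end{itemize}
The second result is a skein-theoretic counterpart of the detection of fibrations by knot Floer homology \cite{Ni07} and by twisted Alexander polynomials \cite{FV11}. It cannot be obtained by setting $q^{\frac12}=-1$, since passing to $\K$ discards torsion and no bimodule is assumed to be generated by $\emptyset$.

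The method is to specialize at infinitely many roots of unity while keeping degrees bounded. It is modeled on the use of reduction modulo primes for Weyl algebras by Tsuchimoto \cite{Ts05}, Belov-Kanel and Kontsevich \cite{BK05}, and Dodd \cite{Do15}. The connection in Proposition \ref{prop:trivial} is a version of the one that Bursztyn \cite{Bur02} attaches to a deformed line bundle. Testing a skein relation on the isolated characters of Dehn fillings is an idea of Detcherry \cite{De26}.

Section 2 states the known results that we use. Section 3 attaches a mapping class to each invertible bimodule, shows that it determines the bimodule, and applies this to cobordisms. Section 4 contains the proofs of three lemmas used in Section 3.

Throughout, $\Sigma$ is a closed connected oriented surface of genus $g\ge2$, and $\K$ is as above. We write $\cS_R=\cS(\Sigma;R)$ and $\cS=\cS_\K$. For $\zeta\in\C^\times$, the notations $\cS_\zeta$ and $\cS_\zeta(M)$ mean $R=\C$ and $q^{\frac12}=\zeta$. The ground ring acts in the same way on both sides of every bimodule. A bimodule $B$ is \emph{invertible} if there is a bimodule $B'$ such that $B\otimes B'$ and $B'\otimes B$ are the regular bimodules.

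Let ${\rm Mod}(\Sigma)$ be the group of orientation-preserving mapping classes, and put
$$\cG=H^1(\Sigma;\Z/2)\rtimes{\rm Mod}(\Sigma).$$
This group acts on each $\cS_R$, with a class $\epsilon\in H^1(\Sigma;\Z/2)$ sending a link $L$ to $(-1)^{\epsilon(L)}L$. For $\phi\in\cG$, let $\cS^\phi$ be $\cS$ with the bimodule structure $x\cdot b\cdot y=\phi(x)by$.

\section{A review of known results}

The algebra $\cS_R$ is generated by finitely many simple curves $J_1,\ldots,J_k$, which do not depend on $R$ \cite{Bu99,AF17}.

For a pants decomposition $P$ and $0\ne x\in\cS_R$, let $d_P(x)$ be the largest geometric intersection number of $P$ with a multi-curve occurring in $x$. If $R$ is a domain, then so is $\cS_R$, and $d_P(xy)=d_P(x)+d_P(y)$ \cite{PS19,BKL}. Fix two pants decompositions $P,P'$ which together fill $\Sigma$, and define the \emph{degree} $|x|=\max\{d_P(x),d_{P'}(x)\}$. For nonzero $x,y$ we get
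\begin{align}
\max\{|x|,|y|\}\le|xy|\le|x|+|y|. \label{eq:degree}
\end{align}
Only finitely many multi-curves have degree at most a given $c$, and only $\emptyset$ has degree $0$. Let $F_c$ denote the span of the multi-curves of degree at most $c$. The degree of a matrix is the largest degree of its entries.

Let $X$ be the ${\rm SL}(2,\C)$-character variety of $\Sigma$. It is irreducible of dimension $6g-6$, and its smooth locus $U$ consists of the irreducible characters. We identify $\cO=\C[X]$ with $\cS_{-1}$, a curve $J$ corresponding to $-\tr J$.

\begin{thm}[\cite{MS21}]\label{thm:MS}
Every automorphism of the $\C$-algebra $\cO$ is induced by a class in $H^1(\Sigma;\Z/2)$ and a homeomorphism of $\Sigma$, possibly orientation-reversing. For $g\ge3$ the group $\cG$ acts faithfully on $\cO$.
\end{thm}

Let $p$ be an odd prime and $\zeta$ a primitive $2p$-th root of unity. Let $T_p$ be the polynomial with $T_p(u+u^{-1})=u^p+u^{-p}$.

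\begin{thm}\label{thm:root}
{\rm(a) \cite{BW16,FKL19}} Sending a multi-curve with components $K_1,\ldots,K_m$ to $\prod_iT_p(K_i)$ defines an isomorphism $\Phi$ from $\cO$ onto the center of $\cS_\zeta$. The algebra $\cS_\zeta$ is a finitely generated $\cO$-module.

{\rm(b) \cite{GJS,FKL23}} The algebra $\cS_\zeta$ is Azumaya over $U$.

{\rm(c) \cite{GJS,FKL23}} For $z,w\in\cO$, choose lifts $\tilde z,\tilde w\in\cS_{\C[[h]]}$ of $\Phi(z),\Phi(w)$, where $q^{\frac12}=\zeta e^h$. The bracket defined by
$$\Phi(\{z,w\})=h^{-1}[\tilde z,\tilde w]\bmod h$$
is a nonzero constant multiple of Goldman's bracket. In particular it is symplectic on $U$.
\end{thm}

Since $T_p$ is odd, $\Phi$ is $\cG$-equivariant. Goldman's bracket is preserved by $\cG$, and its sign is changed by an orientation-reversing homeomorphism.

\begin{thm}[\cite{Hi87,DU95}]\label{thm:H1}
If $g\ge3$, then $H_1(U;\Z)=0$.
\end{thm}

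Indeed, $U$ is homeomorphic to the smooth connected moduli space of stable ${\rm SL}(2,\C)$-Higgs bundles. That space contains, as a Zariski open subset, the cotangent bundle of the moduli space of stable rank $2$ bundles with trivial determinant \cite{Hi87}. The latter is simply connected for $g\ge3$ \cite{DU95}.

For a closed oriented $3$-manifold $Y$, the module $\cS_\zeta(Y)$ is a module over the coordinate ring $\cS_{-1}(Y)$ of the character scheme of $Y$. A knot $K$, which is the function $-\tr K$, acts by inserting $T_p(K)$ \cite{BW16}.

\begin{thm}[{\cite[Proposition 4.4]{De26}}]\label{thm:Det}
Let $\chi$ be an isolated point of the character scheme of $Y$. For all but finitely many $p$, the empty link is nonzero in the localization of $\cS_\zeta(Y)$ at $\chi$.
\end{thm}

\section{Invertible bimodules}\label{sec:main}

\subsection{Notations and techniques}

Let $B$ be an invertible $\cS$-bimodule. By Morita theory we may write $B=e\cS^r$ as a right module, where $e\in M_r(\cS)$ is an idempotent and
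\begin{align}
1=\sum_iu_iev_i \label{eq:full}
\end{align}
for some $u_i,v_i\in M_r(\cS)$. The left action is given by an isomorphism $\theta\colon\cS\to eM_r(\cS)e$.

\begin{lem}\label{lem:model}
There is a finitely generated $\Q$-subalgebra $R\subset\K$, smooth over $\Q[q^{\pm\frac12}]$, such that $e,u_i,v_i\in M_r(\cS_R)$ and $\theta$ restricts to an isomorphism $\cS_R\to eM_r(\cS_R)e$. One can make $R$ contain any given finite subset of $\K$.
\end{lem}

\begin{proof}
Take $R$ so large that $e,u_i,v_i$ and the $\theta(J_l)$ have entries in $\cS_R$. Then $\theta$ maps $\cS_R$ injectively into $eM_r(\cS_R)e$.

Let $y_1,\ldots,y_m$ be the matrix units together with the scalar matrices $J_l$. They generate $M_r(\cS_R)$. Inserting (\ref{eq:full}) between the letters of a word in the $y_l$, and at both ends, shows that $eM_r(\cS_R)e$ is generated by the elements $eu_je$, $ev_ie$ and $ev_iy_lu_je$. Enlarge $R$ so that their finitely many preimages under $\theta$ lie in $\cS_R$. Now the restriction of $\theta$ is onto, and it remains so for every larger $R$. Finally, by generic smoothness, $R$ becomes smooth over $\Q[q^{\pm\frac12}]$ after one more element is inverted.
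\end{proof}

Put $B_R=e\cS_R^r$. The corner $eM_r(\cS_R)e$ is a direct summand of $M_r(\cS_R)$, so every base change of $B_R$ is again an invertible bimodule.

A \emph{special point} is a ring homomorphism $\xi\colon R\to\C$ such that $\zeta=\xi(q^{\frac12})$ is a primitive $2p$-th root of unity for some odd prime $p$. The symbols $\zeta$ and $p$ will always refer to the special point under discussion. We write $B_\xi=B_R\otimes_\xi\C$, and $b(\xi)$ for the image of $b\in B_R$.

Call a set of special points \emph{dense} if no nonzero element of $R$ vanishes at all of them. The set of all special points is dense. Indeed, for $0\ne a\in R$, the image of ${\rm Spec}\,R[a^{-1}]$ in ${\rm Spec}\,\Q[q^{\pm\frac12}]$ omits only finitely many points, because $q^{\frac12}$ is transcendental. Since $R$ is a domain, we have the following rules.
\begin{enumerate}
\item[(D1)] If a dense set is divided into finitely many parts, one part is dense. In particular we may discard the points at which a given nonzero element vanishes, and the points at which $p$ is below a given bound.
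\item[(D2)] A finite homogeneous linear system over $R$ which has a nonzero solution at each point of a dense set has a nonzero solution over $R$. This is seen by looking at the maximal minors.
\end{enumerate}

We also need the estimate
\begin{align}
|\Phi(z)|\ge p|z|\qquad(0\ne z\in\cO). \label{eq:Phi}
\end{align}
Among the multi-curves of top degree in $z$, choose one, $K$, with the most components. Let $K^p$ consist of $p$ parallel copies of $K$. It occurs in $\Phi(K)$ with coefficient $1$. It occurs in $\Phi(K')$ only if $K'$ contains $K$, and for $K'$ occurring in $z$ this forces $K'=K$. So $K^p$ occurs in $\Phi(z)$, which proves (\ref{eq:Phi}).

\subsection{The action on the center}

Let $\xi$ be a special point. By (\ref{eq:full}), multiplication by $e(\xi)$ identifies the center of $\cS_\zeta$ with the center of $e(\xi)M_r(\cS_\zeta)e(\xi)$. By Theorem \ref{thm:root} (a) there is thus an automorphism $\sigma_\xi$ of $\cO$ with
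\begin{align}
\Phi(z)\cdot b=b\cdot\Phi(\sigma_\xi z)\qquad(z\in\cO,\ b\in B_\xi). \label{eq:sigma}
\end{align}

\begin{rmk}\label{rmk:genus}
\rm The same construction applies to an invertible bimodule between the skein algebras of two closed surfaces of genus at least $2$. It gives an isomorphism of their character varieties, so the two surfaces have the same genus. Nothing is therefore lost by working with a single surface.
\end{rmk}

As $R$ is smooth over $\Q[q^{\pm\frac12}]$, the point $\xi$ lifts to a homomorphism $R\to\C[[h]]$ with $q^{\frac12}\mapsto\zeta e^h$. Let $\tilde\cS$ and $\tilde B$ be the resulting base changes of $\cS_R$ and $B_R$. They have no $h$-torsion, and they reduce to $\cS_\zeta$ and $B_\xi$ modulo $h$.

For $z\in\cO$, choose lifts $\tilde z,\tilde z'\in\tilde\cS$ of $\Phi(z),\Phi(\sigma_\xi z)$. By (\ref{eq:sigma}), the formula
$$\nabla_zb=h^{-1}(\tilde z\,b-b\,\tilde z')$$
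defines a $\C[[h]]$-linear operator on $\tilde B$. Left and right multiplications commute, so
\begin{align}
h^2[\nabla_z,\nabla_w]\,b=[\tilde z,\tilde w]\,b-b\,[\tilde z',\tilde w']. \label{eq:curv}
\end{align}

\begin{prop}\label{prop:center}
There are $\phi\in\cG$ and a dense set $\Omega$ of special points such that $\sigma_\xi=\phi$ for all $\xi\in\Omega$.
\end{prop}

\begin{proof}
Divide (\ref{eq:curv}) by $h$ and reduce modulo $h$. This gives
$$\Phi(\{z,w\})\cdot b=b\cdot\Phi(\{\sigma_\xi z,\sigma_\xi w\})$$
for all $b\in B_\xi$. Comparing with (\ref{eq:sigma}), we see that $\sigma_\xi$ preserves the bracket. By Theorems \ref{thm:MS} and \ref{thm:root} (c), $\sigma_\xi$ is induced by an element of $\cG$.

Choose $c$ so that $e$ and all the $\theta(J_l)$ have degree at most $c$. At $\xi$ we have
$$\Phi(\sigma_\xi J_l)\,e=\theta(T_p(J_l)),$$
and the right side has degree at most $pc$ by (\ref{eq:degree}). Since $e(\xi)\ne0$, inequalities (\ref{eq:degree}) and (\ref{eq:Phi}) give $|\sigma_\xi J_l|\le c$.

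Now $\sigma_\xi J_l$ is a simple curve up to sign, so it has only finitely many possible values, independently of $\xi$. The $J_l$ generate $\cO$, so only finitely many automorphisms occur among the $\sigma_\xi$. Apply (D1).
\end{proof}

\subsection{Bimodules that act trivially on the center}

The next two lemmas are proved in Section \ref{sec:proofs}. We regard $\cS_\zeta$ as a coherent sheaf on $X$ by means of $\Phi$.

\begin{lem}\label{lem:extend}
If $g\ge3$, then $\Gamma(U,\cS_\zeta)=\cS_\zeta$.
\end{lem}

\begin{lem}\label{lem:line}
If $g\ge3$, then an algebraic line bundle on $U$ which admits a flat connection is algebraically trivial.
\end{lem}

\begin{prop}\label{prop:trivial}
Let $g\ge3$, and let $\xi$ be a special point with $\sigma_\xi={\rm id}$. Then $B_\xi=b_\xi\cS_\zeta$ for some $b_\xi\in B_\xi$ commuting with all of $\cS_\zeta$.
\end{prop}

\begin{proof}
The two actions of $\cO$ on $B_\xi$ agree. Hence
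$$L=\{b\in B_\xi\colon xb=bx\ \text{for all}\ x\in\cS_\zeta\}$$
is an $\cO$-submodule. It is cut out by the finitely many $\cO$-linear conditions $J_lb=bJ_l$, so its formation commutes with localization. Over $U$ the algebra $\cS_\zeta$ is Azumaya and $B_\xi$ is invertible. Therefore $L|_U$ is a line bundle, and multiplication gives
\begin{align}
(L\otimes_\cO\cS_\zeta)|_U\cong B_\xi|_U. \label{eq:Az}
\end{align}

We construct a flat connection on $L|_U$. Take $\tilde z'=\tilde z$, so that $\nabla_z=h^{-1}{\rm ad}\,\tilde z$. Let $D_z$ be the derivation $h^{-1}{\rm ad}\,\tilde z$ of $\tilde\cS$. Both operators descend modulo $h$, and for $x\in\cS_\zeta$, $b\in B_\xi$ we have
$$\nabla_z(xb-bx)=\big((D_zx)b-b(D_zx)\big)+\big(x\nabla_zb-(\nabla_zb)x\big).$$
So $\nabla_z$ preserves $L$. Replacing $\tilde z$ by $\tilde z+hy$ adds ${\rm ad}\,y$ to $\nabla_z$, and this vanishes on $L$. Thus $\nabla_z|_L$ does not depend on the lift, and it is $\C$-linear in $z$. On $L$ we have
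$$\nabla_z(wb)=\{z,w\}b+w\nabla_zb,\qquad \nabla_{zw}=z\nabla_w+w\nabla_z,\qquad[\nabla_z,\nabla_w]=\nabla_{\{z,w\}}.$$
The first identity is the Leibniz rule for ${\rm ad}\,\tilde z$. The second follows by taking $\tilde z\tilde w$ as the lift of $\Phi(zw)$. The third follows from (\ref{eq:curv}) by taking $h^{-1}[\tilde z,\tilde w]$ as the lift of $\Phi(\{z,w\})$.

By the first two identities, $dz\mapsto\nabla_z$ extends to an $\cO$-linear map from $1$-forms to first-order differential operators on $L$. On $U$ the bracket identifies $1$-forms with vector fields, so we obtain a connection on $L|_U$. It is flat by the third identity.

By Lemma \ref{lem:line}, $L|_U$ has a nowhere vanishing section $b_\xi$. Since $B_\xi$ is a direct summand of $\cS_\zeta^r$, Lemma \ref{lem:extend} gives $\Gamma(U,B_\xi)=B_\xi$. So $b_\xi\in L$, and taking sections over $U$ in (\ref{eq:Az}) gives $B_\xi=b_\xi\cS_\zeta$.
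\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:main}
Let $g\ge3$. Every invertible $\cS(\Sigma;\K)$-bimodule is isomorphic to $\cS^\phi$ for a unique $\phi\in\cG$. Thus the group of $\K$-linear autoequivalences of the category of $\cS(\Sigma;\K)$-modules, up to natural isomorphism, is $H^1(\Sigma;\Z/2)\rtimes{\rm Mod}(\Sigma)$.
\end{thm}

\begin{proof}
Let $B$ be invertible, and take $\phi$ and $\Omega$ from Proposition \ref{prop:center}. Replacing $\theta$ by $\theta\circ\phi^{-1}$, we may assume $\sigma_\xi={\rm id}$ for all $\xi\in\Omega$. We must show $B\cong\cS$. Let $e_1,\ldots,e_r$ be the columns of $e$, and let $c=|e|$.

For $\xi\in\Omega$, take $b_\xi$ from Proposition \ref{prop:trivial}. Some column $e_j(\xi)$ is nonzero, and it equals $b_\xi s$ with $0\ne s\in\cS_\zeta$. Applying (\ref{eq:degree}) to each entry gives $|b_\xi|\le c$. Hence the linear system
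$$b\in F_c^r,\qquad eb=b,\qquad\theta(J_l)b=bJ_l\quad(1\le l\le k)$$
has a nonzero solution at each point of $\Omega$. By (D2) it has a nonzero solution $b\in B_R$. The map $\cS\to B$, $x\mapsto bx$, is then a bimodule map. It is injective because $\cS$ is a domain.

To prove surjectivity, use (D1) to assume that $b(\xi)\ne0$ and $p>c$ for all $\xi\in\Omega$. The element $b(\xi)$ commutes with $\cS_\zeta$, so $b(\xi)=b_\xi\Phi(z)$ for some $0\ne z\in\cO$. By (\ref{eq:degree}) and (\ref{eq:Phi}) we have $p|z|\le c$. Therefore $z$ is a constant, and $b(\xi)$ generates $B_\xi$.

For each $j$ we can thus write $e_j(\xi)=b(\xi)s$, and $s\in F_c$ by (\ref{eq:degree}). So the linear system $\lambda e_j=bs$, in a scalar $\lambda$ and an element $s\in F_c$, has a nonzero solution at each point of $\Omega$. By (D2) it has one over $R$. Here $\lambda\ne0$, since $b\ne0$ and $\cS$ is a domain. Hence $e_j\in b\cS$ for all $j$, and $B=b\cS$.

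For uniqueness, suppose $\cS^\phi\cong\cS^\psi$. Then $\phi$ and $\psi$ differ by conjugation by a unit of $\cS$. Units are scalars by (\ref{eq:degree}), so $\phi$ and $\psi$ agree on $\cS$. They induce the same signed permutation of multi-curves, and $\phi=\psi$ by Theorem \ref{thm:MS}.
\end{proof}

\subsection{Product cobordisms}

Let $C$ be a compact connected oriented $3$-manifold with $\partial C=\Sigma_1\sqcup-\Sigma_0$, where $\Sigma_0,\Sigma_1$ are closed connected surfaces of genus at least $2$. Then $\cS(C;\K)$ is a left module over $\cS(\Sigma_1;\K)$ and a right module over $\cS(\Sigma_0;\K)$. We call $C$ \emph{atoroidal} if it contains no incompressible torus.

\begin{prop}\label{prop:incomp}
If $\cS(C;\K)$ is invertible, then $\partial C$ is incompressible.
\end{prop}

\begin{proof}
Suppose an essential simple curve $J\subset\partial C$ bounds a disk in $C$. Let $L$ be a link meeting this disk transversely in $n$ points. Acting on $L$ by $J^m$ inserts, next to the disk, the $m$-th power of one element of the Temperley--Lieb algebra on $n$ strands. That algebra is finite-dimensional, so a nonzero polynomial in $J$ annihilates $L$. On the other hand, an invertible bimodule is nonzero and projective on each side. It is therefore torsion-free over these two domains, a contradiction.
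\end{proof}

\begin{prop}\label{prop:traces}
If $\cS(C;\K)$ is invertible, then there is a homeomorphism $f\colon\Sigma_1\to\Sigma_0$ with the following property. For every closed oriented hyperbolic $3$-manifold $Y$ containing $C$, with holonomy $\rho$, and every essential simple curve $J\subset\Sigma_1$,
$$\tr^2\rho(J)=\tr^2\rho(f(J)).$$
\end{prop}

\begin{proof}
By Remark \ref{rmk:genus} we may identify both $\Sigma_i$ with $\Sigma$. Put $B=\cS(C;\K)$ and use the notation of Section 3.1. The module $\cS(C;R)$ may have torsion, so it has to be compared with $B_R$ with some care.

We have $\cS(C;\K)=\varinjlim\cS(C;R)$, the limit being over the finitely generated subalgebras $R\subset\K$. For large $R$, choose $m_j\in\cS(C;R)$ mapping to the columns $e_j\in B$. Define a map of right modules
$$\iota\colon B_R\to\cS(C;R),\qquad(s_1,\ldots,s_r)^T\mapsto\sum_jm_js_j.$$
Over $\K$ this is the identity of $B$. Enlarge $R$ so that $\emptyset\in B$ is given by an element $b_0\in B_R$, and so that the finitely many identities
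$$J_l\cdot\iota(e_j)=\iota(\theta(J_l)e_j),\qquad\iota(b_0)=\emptyset$$
hold in $\cS(C;R)$. Then $\iota$ is a bimodule map whose image contains $\emptyset$. We take $R$ smooth, as in Lemma \ref{lem:model}.

Let $\phi$ and $\Omega$ be given by Proposition \ref{prop:center}, and let $f$ represent the mapping class underlying $\phi$. Fix $J$ and write $\phi(J)=\eta f(J)$ with $\eta=\pm1$. For $\xi\in\Omega$, applying $\iota$ to (\ref{eq:sigma}) with $b=b_0(\xi)$ gives
$$T_p(J)\cdot\emptyset=\eta\;\emptyset\cdot T_p(f(J))\qquad\text{in }\cS_\zeta(C).$$
So the function $J-\eta f(J)\in\cS_{-1}(Y)$ annihilates $\emptyset\in\cS_\zeta(Y)$. By (D1) this happens for arbitrarily large $p$.

The holonomy of $Y$ lifts to ${\rm SL}(2,\C)$, and by Weil's local rigidity its character $\chi$ is isolated. By Theorem \ref{thm:Det}, $J-\eta f(J)$ cannot be a unit in the local ring at $\chi$. Hence it vanishes at $\chi$.
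\end{proof}

The remaining step is topological, and is also proved in Section \ref{sec:proofs}.

\begin{lem}\label{lem:close}
Suppose that $C$ is irreducible and atoroidal, has incompressible boundary, and is not a product. Let $f\colon\Sigma_1\to\Sigma_0$ be a homeomorphism. Then there are a closed oriented hyperbolic $3$-manifold $Y$ containing $C$, with holonomy $\rho$, and an essential simple curve $J\subset\Sigma_1$ such that $\tr^2\rho(J)\ne\tr^2\rho(f(J))$.
\end{lem}

\begin{thm}\label{thm:product}
Let $C$ be an irreducible atoroidal cobordism between closed connected surfaces of genus at least $2$. Then $\cS(C;\K)$ is an invertible bimodule if and only if $C\cong\Sigma_0\times[0,1]$.
\end{thm}

\begin{proof}
The skein module of a product is the skein algebra, which is invertible. The converse follows from Propositions \ref{prop:incomp} and \ref{prop:traces} and Lemma \ref{lem:close}.
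\end{proof}

\begin{cor}\label{cor:fiber}
Let $M$ be a closed oriented hyperbolic $3$-manifold, and $F\subset M$ a closed connected oriented non-separating surface of genus at least $2$. Let $C$ be $M$ cut open along $F$. Then $F$ is a fiber of a fibration of $M$ over the circle if and only if $\cS(C;\K)$ is an invertible $\cS(F;\K)$-bimodule.
\end{cor}

\begin{proof}
The surface $F$ is a fiber exactly when $C$ is a product. If $\cS(C;\K)$ is invertible, then $F$ is incompressible by Proposition \ref{prop:incomp}. So $C$ is irreducible and atoroidal, because $M$ is. Now apply Theorem \ref{thm:product}.
\end{proof}

\begin{rmk}
\rm Three cases are left open. In genus $2$, Proposition \ref{prop:center} holds, but our proofs of Lemmas \ref{lem:extend} and \ref{lem:line} do not, and we do not classify the invertible bimodules. We do not treat cobordisms containing essential tori. Nor do we treat algebraic values of $q$, for which there is no dense set of special points.
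\end{rmk}

\section{Proofs of the lemmas in Section \ref{sec:main}}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:extend}]
As $g\ge3$, there are disjoint, non-isotopic, essential separating curves $J,J'\subset\Sigma$. We first show that $\cS_\zeta$ is a free left module over the polynomial ring $\C[J,J']$.

Filter $\cS_\zeta$ by the intersection number with $J\cup J'$. Multiplication by $J$ or $J'$ raises neither of the two intersection numbers. Let $K$ be a multi-curve meeting $J$ minimally, in $a$ points. If $a=0$, then $JK$ is the multi-curve $J\sqcup K$. If $a>0$, then in the associated graded module
$$JK=\zeta^a\,\tau K+\zeta^{-a}\,\tau^{-1}K,$$
where $\tau$ shifts the strands of $K$ by one step along $J$. Indeed, each of the other $2^a-2$ resolutions has an arc turning back at $J$, so it can be isotoped to meet $J$ fewer times. The same holds for $J'$.

In Dehn--Thurston coordinates for a pants decomposition containing $J$ and $J'$, these operations change the two corresponding twist coordinates by one. So each graded piece is a direct sum of modules $V\otimes V'$. Here $V$ is either $\C[J]$, or $\C[u^{\pm1}]$ with $J$ acting as $u+u^{-1}$, and likewise for $V'$. All these modules are free over $\C[J,J']$. Hence so is $\cS_\zeta$.

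It follows that the central elements $z=T_p(J)+2$ and $z'=T_p(J')+2$ form a regular sequence on $\cS_\zeta$. Therefore
$$\cS_\zeta[z^{-1}]\cap\cS_\zeta[z'^{-1}]=\cS_\zeta\qquad\text{inside }\cS_\zeta\otimes_\cO\C(X).$$
Under $\Phi$ these elements correspond to $2-\tr J$ and $2-\tr J'$. Both vanish at every reducible character, since $J$ and $J'$ are null-homologous. Thus the open sets $\{z\ne0\}$ and $\{z'\ne0\}$ lie in $U$. As $\cS_\zeta$ is torsion-free, every section over $U$ lies in the above intersection.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:line}]
Let $L$ be such a line bundle. By Theorem \ref{thm:H1} its monodromy is trivial, so $c_1(L)=0$ in $H^2(U;\Z)$. For each $n\ge1$, the Kummer sequence shows that $c_1$ embeds ${\rm Pic}(U)/n\,{\rm Pic}(U)$ in $H^2(U;\Z/n)$. Hence $L$ is divisible by every $n$ in ${\rm Pic}(U)$.

Let $\overline U$ be a smooth projective compactification of $U$. The map $H_1(U;\Z)\to H_1(\overline U;\Z)$ is onto, so $H^1(\overline U;\cO_{\overline U})=0$ and ${\rm Pic}(\overline U)$ is finitely generated. Its quotient ${\rm Pic}(U)$ is finitely generated too. In such a group only $0$ is divisible by every $n$.
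\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:close}]
Let $V$ be the characteristic submanifold of $C$ \cite{JS79,Jo79}. Every essential singular annulus in $C$ is properly homotopic into $V$. If $V$ contained $\Sigma_0$, then $C$ would be an $I$-bundle with two boundary components, that is, a product. So $V\cap\Sigma_0$ is empty or has an essential boundary curve. Choose an essential simple curve $K\subset\Sigma_0$, which in the second case meets that boundary curve essentially. Then
\begin{itemize}
\item[$(*)$] no essential singular annulus in $C$ has a boundary curve which lies in $\Sigma_0$ and is homotopic there to a nonzero power of $K$.
\end{itemize}
Put $J=f^{-1}(K)$.

Let $Z_0,Z_1$ be compact oriented hyperbolic $3$-manifolds, each with connected totally geodesic boundary of the same genus as $\Sigma_0$; see \cite{PZ96}. They are irreducible and atoroidal, have incompressible boundary, and contain no essential singular annulus. Form
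$$W=Z_0\cup_{\Sigma_0}C\cup_{\Sigma_1}Z_1.$$
Let $W^\circ$ be $W$ minus a thin open tubular neighborhood of $K$, and let $\Sigma^\circ=\Sigma_0\cap W^\circ$. Cutting $W^\circ$ along $\Sigma^\circ\cup\Sigma_1$ gives copies of $Z_0$, $C$ and $Z_1$. The cutting surfaces are incompressible in these pieces, so $W^\circ$ is irreducible and $\Sigma_1$ is incompressible in it.

\medskip
\emph{The interior of $W^\circ$ is hyperbolic.} Let $T\subset W^\circ$ be an incompressible torus, isotoped to meet $\Sigma^\circ\cup\Sigma_1$ minimally. The pieces are atoroidal, so $T$ is cut into incompressible annuli.

An annulus in $Z_1$ would be boundary-parallel, contradicting minimality. So $T$ misses $Z_1$. An annulus in $Z_0$ is parallel to an annulus of $\Sigma_0$, which by minimality contains $K$. Hence all curves of $T\cap\Sigma_0$ are parallel to $K$. By $(*)$, the annuli of $T$ in $C$ are then parallel into $\Sigma_0$ as well.

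Thus $T$ can be isotoped into a collar of $\partial W^\circ$, and it is boundary-parallel. Moreover $W^\circ$ is not Seifert fibered, since it has boundary and contains the closed incompressible surface $\Sigma_1$ of genus at least $2$. By Thurston's hyperbolization theorem \cite{Th82}, its interior has a complete hyperbolic structure of finite volume. Let $\rho_\infty$ be the holonomy.

\medskip
\emph{The curve $J$ is not peripheral in $W^\circ$.} Suppose it is. Then $J$ is homotopic in $W$ to $K^n$ for some $n$, and $n\ne0$ because $\Sigma_1$ is incompressible in $W$. Make the homotopy transverse to $\Sigma_0\cup\Sigma_1$ and remove the trivial circles. The remaining circles cut it into singular annuli, each lying in one of $Z_0$, $C$, $Z_1$.

Follow these annuli from $K^n$ until $\Sigma_1$ is first reached. An annulus in $Z_0$ is inessential. By $(*)$, so is an annulus in $C$ that starts at a curve homotopic in $\Sigma_0$ to $K^n$. By induction, every circle we pass is mapped to a curve homotopic in $\Sigma_0$ to $K^n$. The last annulus lies in $C$ and joins such a curve to $\Sigma_1$. It is essential, which contradicts $(*)$.

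\medskip
Consequently $\rho_\infty(J)$ is loxodromic, and $\tr^2\rho_\infty(J)\ne4$. In the copy of $C$ inside $W^\circ$, the curve $K=f(J)$ is peripheral, so $\tr^2\rho_\infty(K)=4$. By Thurston's hyperbolic Dehn filling theorem \cite{Th79}, the fillings of $W^\circ$ along a sequence of slopes tending to infinity are eventually hyperbolic, and their holonomies converge to $\rho_\infty$ on $\pi_1(W^\circ)$. Each filling contains $C$. Any sufficiently late one is the required $Y$.
\end{proof}

\end{document}
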